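\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{The Ricci flow and quantum field theory in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
To one loop, the renormalization group flow of a nonlinear $\sigma$-model is the Ricci flow. We derive a non-perturbative form of this statement from the axioms of local relativistic quantum field theory. On a logarithmic length scale, the order parameters of any sequence of two-dimensional theories converge, along an ultrafilter, to a Markov diffusion obeying the gradient estimate of a super Ricci flow. If the diffusion lives on a manifold, its metric is a supersolution of the Ricci flow, and it is a solution precisely when the field satisfies a wave map equation. It follows that the one-loop $\beta$-function of the $O(N)$-model is extremal among all theories with the same order parameter, and that a target with non-amenable fundamental group cannot persist to arbitrarily short distances.
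\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
This paper shows that the Ricci flow governs the scale dependence of two-dimensional quantum field theories, as a consequence of locality, Lorentz invariance and unitarity. We use no Lagrangian, no perturbation series and no conformal symmetry.

The $\sigma$-model of a flat torus is well understood. Posthuma \cite{Pos} constructs it from representations of a Heisenberg group as a conformal field theory in the sense of Segal \cite{Se}, and it also exists as a net of von Neumann algebras \cite{AGT}. A curved target has no such group of symmetries, and scale invariance is lost. Polyakov \cite{Pol} for spheres, and Friedan \cite{Fr} in general, computed that to first order the metric of the target changes with the length scale by its Ricci tensor. This is a calculation in perturbation theory, and it leaves open what can be said about a theory that is given only by its operators.

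Our answer is as follows. Take any sequence of theories and any numbers $\ep\to0$, and assign to the length $e^{-s/\ep}$ the \emph{depth} $s$. An order parameter at depth $s$ is the average, over that length, of a bounded observable localized at a greater depth. Theorem \ref{main}, which has no further hypotheses, says that the order parameters converge to a Markov process in $s$. Its martingales are continuous, and the rates of their quadratic variations are submartingales. The last property is the gradient estimate by which super Ricci flows are recognized \cite{MT,KoS}. If the process contains a diffusion on a closed manifold with generator $\Delta_{g_s}+V_s$, Theorem \ref{ricci} deduces that
\[
\partial_sg+\mathcal{L}_Vg\ \leq\ 2\Ric(g).
\]
The time of the Ricci flow is $-s$, and $V$ can be removed by diffeomorphisms. We also identify the difference of the two sides: it is the mean square of the failure of the classical equation of motion. So the classical equation implies Friedan's flow, and additional degrees of freedom can push the flow in one direction only. For an $O(N)$ order parameter the diffusion need not be assumed, and we obtain Polyakov's coefficient $(N-2)/2\pi$ as a universal bound (Theorem \ref{sphere}). Corollary \ref{amenable} is a non-perturbative Landau pole theorem.

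The proof has three steps. First, a small region looks Poincar\'e invariant to any distant observer, with an error that is a power of its size. Second, averages over double cones form a martingale in the two lightlike directions. Lorentz invariance makes its second moment a function of the area alone, and the mixed second difference of that moment is a square. Third, spatial averages satisfy canonical commutation relations in an approximate form, and together with positivity of the energy these exclude jumps. This last step is what survives of the Heisenberg group.

Friedan's calculation has been made rigorous at the level of formal power series in \cite{Ng,GW,CDDR}. We know of no earlier derivation from non-perturbative axioms. For scale invariant theories our inequality becomes the nonnegativity of the Ricci curvature predicted by Kontsevich and Soibelman \cite[\S2]{KS}. The idea that unitarity should be responsible for it is Kontsevich's, see \cite{So}, and limits of conformal theories are studied in \cite{RW,OW}. Our concern is the non-stationary case. Sequences of local observables of shrinking size go back to the scaling algebras of \cite{BV}. The use of boosted double cones to turn a positivity property into convexity is familiar from the entropic $c$-theorem \cite{CH}, and convexity of second moments is the weak Bakry--\'Emery condition of \cite{AGS}.

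We do not construct $\sigma$-models with curved targets. The results apply to any such construction that satisfies the axioms, but the examples verified here are flat. We also do not prove that the limiting diffusion always lives on a manifold.

\subsubsection*{\textbf{Outline of the paper}}
Section \ref{s1} fixes the axioms and proves local Poincar\'e invariance. Section \ref{s2} proves convexity in the length scale, and Section \ref{s3} the fourth moment estimate that excludes jumps. The diffusion is constructed in Section \ref{s4}. Section \ref{s5} draws the geometric conclusions.

\section{Local Poincar\'e invariance}\label{s1}
\subsection{Quantum field theories}
On the Minkowski plane we use the coordinates $u=x^1+x^0$ and $v=x^1-x^0$. Two points are spacelike separated when $(u-u')(v-v')>0$. Double cones are rectangles, and we put $O(\ell)=(-\ell,\ell)^2$. The time zero line $u=v$ is called the \emph{axis}. The boost of rapidity $\kappa$ is $(u,v)\mapsto(e^\kappa u,e^{-\kappa}v)$.

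\begin{definition}\label{qft}
A \emph{theory} consists of von Neumann algebras $\A(O)$ on a Hilbert space, one for each double cone, a strongly continuous unitary representation $U$ of the connected Poincar\'e group, and an invariant unit vector $\Omega$, such that:
\begin{itemize}
\item[$i)$] $\A(O)$ increases with $O$, is covariant under $U$, and commutes with $\A(O')$ when $O'$ is spacelike to $O$;
\item[$ii)$] energy and momentum satisfy $H\geq|P|$;
\item[$iii)$] $\Omega$ is cyclic and separating for the algebra generated by the $\A(O)$ in the wedge $u,v>0$. The modular unitary $\Delta^{it}$ is the boost of rapidity $-2\pi t$, and the modular conjugation satisfies $J\A(O)J=\A(-O)$.
\end{itemize}
\end{definition}

Condition $iii)$ is the Bisognano--Wichmann property. It holds for the nets generated by Wightman fields \cite{BW} and for conformal nets \cite{BGL}.

We write $\omega=\langle\Omega,\cdot\,\Omega\rangle$, and call $\|A\Omega\|$ the \emph{vacuum norm} of $A$. Translations and boosts act on operators by $\tau_p$ and $\alpha_\kappa$. For a finite measure $\nu$ on the plane put
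\[
x(\nu)=\int\tau_px\,d\nu(p).
\]
An operator has \emph{size} $\lambda$ if it lies in $\A(O(\lambda))$, and is \emph{$\ell$-distant} if it commutes with $\A(O(\ell))$. If $y$ is $\ell$-distant and $0\leq y\leq1$, then $\omega(y\,\cdot)$ is a positive functional on $\A(O(\ell))$, dominated by $\omega$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Small regions seen from a distance}
\begin{lemma}\label{inv}
Let $x$ have size $\lambda$ and let $y$ be $\ell$-distant. If $x'=\tau_px$ with $p\in O(\lambda)$, or $x'=\alpha_\kappa x$ with $|\kappa|\leq1$, then
\[
|\omega(y(x'-x))|\leq C\|x\|\|y\|\,\lambda/\ell .
\]
\end{lemma}
\begin{proof}
We may assume that $\|x\|=\|y\|=1$ and that $\lambda/\ell$ is small. Let $e$ be one of the future directed lightlike vectors $(1,0)$, $(0,-1)$. By positivity of the energy, $z\mapsto\omega(y\,\tau_{ze}x)$ extends holomorphically to the upper half plane and $z\mapsto\omega(\tau_{ze}(x)y)$ to the lower one, both with modulus at most $1$. By locality they agree for real $|z|<\ell/2$. Cauchy's estimate on the disk of radius $\ell/2$ gives the claim for translations.

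For boosts we use the first part to move $x$ into $(0,2\lambda)^2$, which lies in the wedge. Put $\tilde x=Jx^*J$, and let $B(\kappa)$ be the unitary implementing $\alpha_\kappa$. The vector $B(\kappa)x\Omega$ extends holomorphically to $0\leq\operatorname{Im}\kappa\leq\pi$ with norm at most $1$, and $B(\kappa+i\pi)x\Omega=B(\kappa)\tilde x\Omega$. Hence the functions
\[
F(\kappa)=\omega(y\,\alpha_\kappa x),\qquad G(\kappa)=\omega(\alpha_\kappa(\tilde x)y)=\langle Jy\Omega,B(\kappa)x\Omega\rangle
\]
extend to this strip, with
\[
F(\kappa+i\pi)=\omega(y\,\alpha_\kappa\tilde x),\qquad G(\kappa+i\pi)=\omega(\alpha_\kappa(x)y).
\]
For real $|\kappa|<K=\log(\ell/2\lambda)$, both $\alpha_\kappa x$ and $\alpha_\kappa\tilde x$ commute with $y$. There $F(\kappa+i\pi)=G(\kappa)$ and $G(\kappa+i\pi)=F(\kappa)$. So $F$ continues to a holomorphic function of $e^\kappa$ on the annulus $e^{-K}<|e^\kappa|<e^K$, bounded by $1$. Its $k$-th Laurent coefficient is at most $e^{-|k|K}$, and the claim follows.
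\end{proof}

The continuation around the annulus is a local version of the argument relating spin to statistics, cf.\ \cite{GL}.

Call an operator $z$ of size $\lambda$ and norm at most $C$ \emph{screened} if $|\omega(yz)|\leq C\|y\|\lambda/\ell$ for every $\ell$ and every $\ell$-distant $y$. Suppose that $x$ has size $\lambda$ and $\|x\|\leq1$. By Lemma \ref{inv}, the operator $\alpha_\kappa x-x$ is screened for $|\kappa|\leq1$, with size $C\lambda$. So is $x(\nu-\nu')$, for probability measures $\nu,\nu'$ supported in $O(C\lambda)$.

\begin{lemma}\label{screen}
Let $z$ be screened of size $\lambda\leq L$. Then $\|z(\nu)\Omega\|\leq C(\lambda/L)^{1/8}$ in each of the following cases:
\begin{itemize}
\item[$i)$] $\nu$ is a probability measure on the axis which gives mass at most $Cr/L$ to intervals of length $r\geq\lambda$;
\item[$ii)$] $\nu$ is the uniform probability measure on a rectangle with sides at least $L$.
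\end{itemize}
\end{lemma}
\begin{proof}
For $p$ on the axis we have $|\omega(\tau_p(z^*)z)|\leq C\min(1,\lambda/|p|)$. In case $i)$, split the double integral for $\|z(\nu)\Omega\|^2$ at distance $\sqrt{\lambda L}$. This gives $\|z(\nu)\Omega\|\leq C(\lambda/L)^{1/4}$. In case $ii)$, let $\nu'$ be uniform on a segment of the axis of length $\sqrt{\lambda L}$. Then $\nu*\nu'$ differs from $\nu$ by $C(\lambda/L)^{1/2}$ in total variation, and $\|z(\nu*\nu')\Omega\|\leq\|z(\nu')\Omega\|\leq C(\lambda/L)^{1/8}$.
\end{proof}

\section{Convexity in the length scale}\label{s2}
\subsection{Averages over rectangles}
Fix a self-adjoint $x$ of size $\lambda$ with $\|x\|\leq1$, and let $X(\Pi)$ be its average over a rectangle $\Pi$. Cutting $\Pi$ into halves $\Pi',\Pi''$ along either coordinate defines a \emph{Haar coefficient}
\[
Y=\tfrac12\big(X(\Pi')-X(\Pi'')\big).
\]
Cutting it into quarters $\Pi_{ab}$ defines
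\[
Q(\Pi)=\tfrac14\big(X(\Pi_{11})-X(\Pi_{12})-X(\Pi_{21})+X(\Pi_{22})\big).
\]
Integration by parts shows that $Q(\Pi)$ is the wave operator $\partial_u\partial_v\tau_{(u,v)}x$, integrated against a product of two tent functions. For $j\in\Z$ put
\[
\Pi_j=[0,2^{-\lceil j/2\rceil}]\times[0,2^{-\lfloor j/2\rfloor}],\qquad L_j=2^{-j/2},\qquad Q_j=Q(\Pi_j).
\]
The unit of length is arbitrary.

\begin{proposition}\label{convex}
Let $y$ be $\ell$-distant with $0\leq y\leq1$, and put $m_j=\omega(yX(\Pi_j)^2)$. Let $Y$ be either Haar coefficient of $\Pi_j$. Up to errors $O((\lambda/L_j)^{1/8}+L_j/\ell)$,
\[
m_{j+1}-m_j=\omega(yY^2),\qquad m_{j+2}-2m_{j+1}+m_j=\omega(yQ_j^2).
\]
\end{proposition}
\begin{proof}
We may assume $\lambda\leq L_j\leq c\ell$, and we ignore errors of the stated size. Let $\Pi\subset O(CL_j)$ have sides comparable to $L_j$. By Lemma \ref{inv}, $\omega(yX(\Pi)^2)$ does not change when the operator $X(\Pi)$ is translated by $O(L_j)$ or boosted by a bounded rapidity. The boosted operator is the average of $\alpha_\kappa x$ over the boosted rectangle. By Lemma \ref{screen} we can replace $\alpha_\kappa x$ by $x$ in that average. Thus $\omega(yX(\Pi)^2)$ depends only on the area of $\Pi$, and it equals $m_i$ when the area is $2^{-i}$.

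The first formula now follows from the identity
\[
X(\Pi)^2+Y^2=\tfrac12\big(X(\Pi')^2+X(\Pi'')^2\big).
\]
For the second, cut $\Pi_j$ in the other direction, and let $Y',Y''$ be the Haar coefficients of the two halves, taken in the same direction as $Y$. Then $Y=\frac12(Y'+Y'')$ and $Q_j=\frac12(Y'-Y'')$. Hence $Y^2+Q_j^2=\frac12(Y'^2+Y''^2)$, and we apply the first formula to $Y$, $Y'$ and $Y''$.
\end{proof}

So in every theory $m_j$ is a convex function of $j$, up to power corrections.

\subsection{The logarithmic scale}
From now on we fix a sequence of theories $\A_n$, numbers $\ep_n\downarrow0$, and a free ultrafilter on $\mathbb{N}$. The theories may all be the same. Limits in $n$ are taken along the ultrafilter, and the index $n$ is suppressed.

\begin{definition}
An \emph{observable of depth $t\in\R$} is a bounded sequence $x$ of self-adjoint operators whose sizes $\lambda$ satisfy $\lim\ep\log(1/\lambda)\geq t$. For $s<t$, we denote by $x[s]$ the average of $x$ over the segment $0\leq u=v\leq e^{-s/\ep}$ of the axis.
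\end{definition}

Put $R=\log^2(1/\ep)$ and $\rho=e^{-R}$. A quantity is \emph{negligible} if it is $O(\rho^c)$ for some $c>0$. It remains so after multiplication by any power of $1/\ep$. We say that an operator $A$ of size $CL$ is \emph{of order $\eta$ at scale $L$} if
\[
\omega(yA^*A)^{1/2}\leq C\eta\,\omega(y)^{1/2}+O(\rho^c)
\]
for all $(L/\rho)$-distant $y$ with $0\leq y\leq1$. The left side is a seminorm in $A$, and for $y=1$ it is the vacuum norm.

Let $k_0=\lceil R\rceil$. A \emph{comb of length $L$} is the average of $2^{k_0}$ consecutive translates along the axis, with spacing $2^{-k_0}L$, of a probability measure supported in $O(2^{1-k_0}L)$. The uniform measure on a segment of the axis starting at the origin is an example.

\begin{proposition}\label{order}
Let $x$ be an observable of depth $t$ with $\|x\|\leq1$. Let $t_0<t$ and $L\geq e^{-t_0/\ep}$, and put $X=X([0,L]^2)$. The following hold with constants depending only on $t-t_0$.
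\begin{itemize}
\item[$i)$] If $y$ is $(L/\rho)$-distant, $0\leq y\leq1$, and $e^{-t_0/\ep}\leq L_j\leq CL$, then
\[
m_{j+1}-m_j\leq C\ep\,\omega(y)+O(\rho^c).
\]
\item[$ii)$] Let $h$ have integral zero, support in $O(C)$ and $BV$-norm at most $C$. Then $x(L^{-2}h(p/L)\,dp)$ is of order $\sqrt\ep$ at scale $L$.
\item[$iii)$] If $\Pi\subset[0,L]^2$ is a square of side at least $2^{-k}L$, where $1\leq k\leq2R^2$, then $X(\Pi)-X$ is of order $k\sqrt\ep$ at scale $L$.
\item[$iv)$] If $\nu$ is a comb of length $L$, then $x(\nu)-X$ is of order $R\sqrt\ep$ at scale $L$. If $y$ is $(L/\rho^2)$-distant and $0\leq y\leq1$, then
\[
|\omega(y\,x(\nu)^2)-\omega(yX^2)|\leq CR^2\ep\,\omega(y)+O(\rho^c).
\]
\end{itemize}
\end{proposition}
\begin{proof}
$i)$ Let $N=\lfloor(t-t_0)/\ep\rfloor$. For $j\leq i\leq j+N$ the errors in Proposition \ref{convex} are negligible. So in this range the increments $m_{i+1}-m_i$ increase, up to negligible errors. Their sum is at most $\omega(y)$, and the claim follows.

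Since $t_0$ may be increased slightly, $i)$ also applies at all lengths down to $2^{-2R^2}L$. By Proposition \ref{convex} and translation invariance, the Haar coefficients of rectangles in $O(CL)$ with such sides, and with ratio of sides at most $2$, are of order $\sqrt\ep$ at scale $L$.

$ii)$ Expand $h$ in Haar functions on a square containing its support, halving the two coordinates alternately. By the Poincar\'e inequality for $BV$-functions, the $i$-th generation has $L^1$-norm $O(2^{-i/2})$. It therefore contributes a term of order $2^{-i/2}\sqrt\ep$. The remainder after $\lceil R\rceil$ generations has negligible operator norm.

$iii)$ Join the two squares by a chain of $O(k)$ nested squares with ratios at most $2$, and apply $ii)$ to each step.

$iv)$ In the definition of the comb, replace the small measure by the uniform measure on $[0,2^{-k_0}L]^2$. By Lemma \ref{screen} this changes $x(\nu)$ by an operator of negligible vacuum norm. The first claim then follows from $iii)$.

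For the second, let $X^+$ be the translate of $X$ by $L/\rho$ along the axis. It commutes with $X$ and with $S=x(\nu)$, so
\[
S^2-X^2=(S-X^+)^2-(X-X^+)^2+2X^+(S-X).
\]
By $iii)$ and the first claim, $S-X^+$ and $X-X^+$ are of order $R\sqrt\ep$ at scale $L/\rho$. Finally, $yX^+$ is $(cL/\rho)$-distant, so $\omega(yX^+(S-X))$ is negligible by Lemma \ref{inv}.
\end{proof}

\section{The fourth moment}\label{s3}
The aim of this section is the following estimate.

\begin{proposition}\label{fourth}
Let $x$ be an observable of depth $t$ with $\|x\|\leq1$, and let $s<s'\leq t_1<t$. Then
\[
\lim\omega\big((x[s']-x[s])^4\big)\leq C(s'-s)^2,
\]
where $C$ depends only on $t-t_1$.
\end{proposition}

\subsection{An infrared bound}
We begin with a form of the inequality behind the theorems of Mermin--Wagner and Coleman \cite{MW,Co}.

\begin{lemma}\label{wagner}
Let $A$ be self-adjoint of size $L$ and norm differentiable under time translations. Put $e=\omega([A,[H,A]])$. For $0<\delta<1$,
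\[
\|1_{|P|\geq\delta/L}\,A\Omega\|^2\leq CLe\log(2/\delta).
\]
\end{lemma}
\begin{proof}
Let $\mu$ be the spectral measure of $P$ in the vector $H^{1/2}A\Omega$. It has mass $e/2$. For $\xi$ on the axis,
\[
\omega([A,[H,\tau_\xi A]])=2\int\cos(\xi p)\,d\mu(p).
\]
This function is bounded by $e$, and by locality it vanishes for $|\xi|>3L$. So $\mu$ has a density bounded by $CLe$. Since $H\geq|P|$, the quantity to be estimated is at most $\int_{|p|\geq\delta/L}d\mu(p)/|p|$. Use the bound on the density for $|p|\leq1/L$, and the total mass for $|p|>1/L$.
\end{proof}

\subsection{Commuting fields on the axis}
Let $x,s,s',t_1$ be as in Proposition \ref{fourth}. Choose a length $\lambda_0$, equal to $e^{-s/\ep}$ times a power of $2$, with $\ep\log(1/\lambda_0)\to(t_1+t)/2$. Divide the axis into cells of length $\lambda_0$.

Fix a smooth probability density supported in $[\frac14,\frac34]^2$. Let $b_i$ be the average of $x$ against this density, rescaled by $\lambda_0$ and placed over the $i$-th cell. For $i\neq i'$, the operator $b_i$ commutes with $b_{i'}$ and with $[H,b_{i'}]$. Thus the $b_i$ are classical random variables in the state $\omega$. Put
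\[
c_i=[b_i,[H,b_i]]=[b_i-b_{i+1},[H,b_i]].
\]
We have $\|c_i\|\leq C/\lambda_0$. Proposition \ref{order} $ii)$ applies to both $b_i-b_{i+1}$ and $\lambda_0[H,b_i]$. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{ccr}
\lambda_0|\omega(yc_i)|\leq C\ep\,\omega(y)+O(\rho^c)
\end{equation}
whenever $0\leq y\leq1$ and $y$ is $(\lambda_0/\rho)$-distant from the $i$-th cell.

For a dyadic union of cells $I$, let $S_I$ be the average of the $b_i$ in $I$. Put $d_I=\frac12(S_{I'}-S_{I''})$, where $I',I''$ are the halves of $I$. We only use intervals with $\lim\ep\log(1/|I|)\leq t_1$. These contain exponentially many cells, and $S_I$ is a translate of the average of $x$ over a comb.

\begin{lemma}\label{step}
$\omega(d_I^4)\leq CR^4\ep^2$.
\end{lemma}
\begin{proof}
Translate $I$ to the origin, and write $d=d_I$, $L=|I|$, $N=L/\lambda_0$ and $A=d^2$. By Proposition \ref{order}, $d$ is of order $R\sqrt\ep$ at scale $L$. In particular $\omega(A)\leq CR^2\ep$.

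We have $[d,[H,d]]=N^{-2}\sum_{i\in I}c_i$, and therefore
\[
[A,[H,A]]=N^{-2}\sum_{i\in I}\big(d^2c_i+2dc_id+c_id^2\big).
\]
In the $i$-th term, delete from $d$ the cells within distance $2\lambda_0/\rho$ of the $i$-th one. This changes $d$ by $O(1/N\rho)$ in norm, which is negligible, and the square of what remains is an admissible $y$ in \eqref{ccr}. It follows that
\[
L\,\omega([A,[H,A]])\leq C\ep\,\omega(A)+O(\rho^c)\leq CR^2\ep^2 .
\]
By Lemma \ref{wagner}, the part of $A\Omega$ with $|P|\geq\rho^2/L$ has squared norm at most $CR^3\ep^2$.

The remaining part has norm at most $2\|\bar A\Omega\|$, where $\bar A$ is the average of $A$ over a segment of the axis of length $L/\rho^2$. Now $\|\bar A\Omega\|^2$ is an average of the numbers $\omega(\tau_\xi(A)d^2)$. Those with $|\xi|\leq3L/\rho$ have total weight $O(\rho)$. For the others $\tau_\xi A$ is $(L/\rho)$-distant, so they are at most $CR^2\ep\,\omega(A)+O(\rho^c)\leq CR^4\ep^2$.
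\end{proof}

\begin{proof}[Proof of Proposition \ref{fourth}]
Put $B=\lceil R^2\rceil$. Let $I_0=[0,e^{-s/\ep}]$, and let $I_{k+1}$ be chosen uniformly at random among the $2^B$ dyadic subintervals of $I_k$ of length $2^{-B}|I_k|$. We stop at $K=\lfloor(s'-s)/(\ep B\log2)\rfloor$. Write $\mathbf E$ for $\omega$ followed by the average over these choices. Then
\[
Z_k=S_{I_k}-S_{I_0},\qquad D_k=Z_{k+1}-Z_k
\]
are a classical martingale and its increments. Each $D_k$ is a sum of $B$ terms $\pm d_I$, so Lemma \ref{step} gives
\begin{equation}\label{D4}
\mathbf ED_k^4\leq CB^4R^4\ep^2.
\end{equation}

Fix $I_0,\dots,I_k$, and let $0\leq y\leq1$ be $(2|I_k|/\rho^2)$-distant from $I_k$. The average of $\omega(yD_k^2)$ over $I_{k+1}$ equals that of $\omega(yS_{I_{k+1}}^2)-\omega(yS_{I_k}^2)$. By Proposition \ref{order} $iv)$ we can replace both combs by squares, with an error $CR^2\ep\,\omega(y)+O(\rho^c)$. By Lemma \ref{inv} the position of the smaller square is irrelevant. Summing Proposition \ref{order} $i)$ over $2B$ steps, we find that
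\begin{equation}\label{D2}
\text{the average of }\omega(yD_k^2)\text{ is at most }CB\ep\,\omega(y)+O(\rho^c).
\end{equation}

With $y=1$ this gives $\mathbf EZ_k^2\leq CkB\ep$. Next, delete from $Z_{k-1}$ the cells within distance $3|I_k|/\rho^2$ of $I_k$. The change in norm is $O(2^{-B}\rho^{-2})$, which is negligible, so \eqref{D2} yields
\[
\mathbf E[Z_{k-1}^2D_k^2]\leq Ck(B\ep)^2+O(\rho^c).
\]
Since $\mathbf E[Z_k^3D_k]=0$ and $Z_k=Z_{k-1}+D_{k-1}$, we have
\[
\mathbf EZ_{k+1}^4-\mathbf EZ_k^4\leq\mathbf E[8Z_k^2D_k^2+3D_k^4]\leq C\,\mathbf E[Z_{k-1}^2D_k^2+D_{k-1}^4+D_k^4],
\]
where terms with index $-1$ are zero. Summing over $k$ and using \eqref{D4},
\[
\mathbf EZ_K^4\leq C(KB\ep)^2+CKB^4R^4\ep^2\leq C(s'-s)^2+o(1).
\]

Finally, translate so that $I_K$ begins at the origin. By Proposition \ref{order}, the operators $S_{I_K}-x[s']$ and $S_{I_0}-x[s]$ then tend to zero in the vacuum norm, uniformly in the choices. All four operators involved are bounded averages along the axis of exponentially smaller observables, so their commutators tend to zero in norm. Hence $Z_K$ and $x[s']-x[s]$ have the same fourth moment in the limit.
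\end{proof}

\section{The diffusion of order parameters}\label{s4}
\subsection{Construction}
Let $x,x'$ be observables of depths $t,t'$, and let $s<t$, $s'<t'$ and $s\leq s'$. Each translate of $x'$ along the axis commutes with all but an exponentially small fraction of the translates of $x$ that make up $x[s]$. So $\|[x[s],x'[s']]\|\to0$.

It follows that the sequences $x[s]$, taken modulo sequences of vanishing norm, generate a commutative $C^*$-algebra. The state $\lim\omega$ is a probability measure on its spectrum, and we write $\E$ for the expectation.

\begin{definition}
The \emph{order parameter} $M^x_s$ is the random variable defined by $x[s]$. We denote by $\X_s$ the $\sigma$-algebra generated by the $M^x_s$, for all $x$ of depth greater than $s$, and by $\F_s$ the one generated by the $\X_r$ with $r\leq s$. Both are completed by null sets.
\end{definition}

A \emph{weight at depth $r$} is a sequence $y=w^*w$, where $w$ is a polynomial in operators $x_i[r_i]$ with $r_i\leq r$. We use the same letter for the corresponding random variable. Weights are dense in the nonnegative functions in $L^1(\F_r)$. Put $j(s)=\lfloor2s/(\ep\log2)\rfloor$, so that $L_{j(s)}$ is comparable to $e^{-s/\ep}$.

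\subsection{The gradient estimate}
\begin{theorem}\label{main}
For every sequence of theories and every sequence $\ep\to0$, the order parameters have the following properties.
\begin{itemize}
\item[$i)$] {\rm(Operator products)} Let $x_1,\dots,x_k$ have depth greater than $s$. Let $p_i=e^{-s/\ep}\xi_i$, for fixed distinct points $\xi_i$ of the axis. Then
\[
\lim\omega(\tau_{p_1}x_1\cdots\tau_{p_k}x_k)=\E[M_s^{x_1}\cdots M_s^{x_k}].
\]
\item[$ii)$] {\rm(Markov property)} If $x$ has depth $t$, then $(M^x_s)_{s<t}$ is an $(\F_s)$-martingale. For every real $f\in L^\infty(\X_t)$ there is an observable $x$ of depth $t$ with $\E[f|\F_s]=M^x_s$ for all $s<t$. In particular $\E[f|\F_s]$ is $\X_s$-measurable.
\item[$iii)$] {\rm(Continuity)} Each martingale $M=M^x$ has a version with continuous paths.
\item[$iv)$] {\rm(Gradient estimate)} For $s<t$ the limit
\[
\Gamma_s=\lim_{h\downarrow0}\frac1{2h}\E[(M_{s+h}-M_s)^2|\F_s]
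\]
exists, is $\X_s$-measurable, and is at most $\|x\|^2/(2(t-s))$. For $r<s<t$,
\[
\E[M_s^2|\F_r]-M_r^2=2\int_r^s\E[\Gamma_{s'}|\F_r]\,ds',\qquad\Gamma_r\leq\E[\Gamma_s|\F_r].
\]
\item[$v)$] {\rm(Bochner formula)} Let $y$ be a weight at depth $r$, and let $r<s_1<s_2<t$, where $s_1,s_2$ are points of continuity of $s\mapsto\E[y\Gamma_s]$. Then
\[
\lim\frac1{\ep\log2}\sum_{j(s_1)\leq j<j(s_2)}\omega(yQ_j^2)=\E[y(\Gamma_{s_2}-\Gamma_{s_1})].
\]
\end{itemize}
\end{theorem}
\begin{proof}
We may assume that all observables have norm at most $1$. Proposition \ref{fourth} says that $\E(M_{s'}-M_s)^4\leq C(s'-s)^2$, locally uniformly below $t$. Kolmogorov's criterion gives $iii)$. In particular $M_s$ is continuous in $L^2$.

For $i)$, Lemma \ref{inv} allows us to replace each $x_i$ in turn by $x_i[s']$, with $s'$ slightly larger than $s$. In the vacuum norm, $\tau_{p_i}x_i[s']$ is within $O(\sqrt{s'-s})+o(1)$ of $\tau_{p_i}x_i[s]$. The latter is within $o(1)$ of $x_i[s]$, by Proposition \ref{order}. All these averages commute asymptotically in norm. Now let $s'\downarrow s$.

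For the remaining parts we modify the weights. Let $y$ be a weight at depth $r$, and let $r'>r$ be sufficiently close to $r$. Delete from each $x_i[r_i]$ the translates within distance $4e^{-r'/\ep}$ of the origin. This changes $y$ by an exponentially small amount in norm, and makes it $e^{-r'/\ep}$-distant. We make this change without further comment.

For $ii)$, Lemma \ref{inv} shows that $\omega(y\,x[s])-\omega(yx)\to0$ for $r<s<t$. By continuity in $s$,
\begin{equation}\label{mart}
\E[yM^x_s]=\lim\omega(yx),\qquad r\leq s<t.
\end{equation}
This proves the martingale property.

Suppose that $f$ is a real polynomial in variables $M_t^{x_i}$, composed with a continuous function. Apply the same operations to the $x_i[t]$, taking the self-adjoint part of the polynomial. This gives an observable $z$ of size $2e^{-t/\ep}$, hence of depth $t$. By \eqref{mart},
\[
\E[yf]=\lim\omega(yz)=\E[yM^z_r]
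\]
for all weights at depth $r<t$. Thus $\E[f|\F_r]=M^z_r$.

A general $f\in L^\infty(\X_t)$ is an $L^2$-limit of such functions, with uniformly bounded observables $z^{(k)}$. A diagonal argument produces an observable $x$ of depth $t$ for which $\lim\|(x-z^{(k)})\Omega\|$ tends to zero as $k\to\infty$. Averaging over translations does not increase the vacuum norm. So $M^x_r$ is the $L^2$-limit of the $M_r^{z^{(k)}}$, which is $\E[f|\F_r]$.

For $iv)$, let $y\leq1$ be a weight at depth $r$, and consider $m_j=\omega(yX(\Pi_j)^2)$. For $r<s<t$, the operator $X(\Pi_{j(s)})-x[s]$ tends to zero in the vacuum norm, by Proposition \ref{order}. Therefore
\[
\lim m_{j(s)}=\Lambda(s):=\E[yM_s^2].
\]
On compact subintervals of $(r,t)$ the errors in Proposition \ref{convex} are exponentially small, and there are only $O(1/\ep)$ values of $j$. Hence $\Lambda$ is convex on $(r,t)$, and by continuity on $[r,t)$. By density the same is true for every nonnegative $y\in L^1(\F_r)$.

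Taking $r=s$, we see that
\[
\frac1{2h}\big(\E[M_{s+h}^2|\F_s]-M_s^2\big)
\]
decreases as $h\downarrow0$. It is nonnegative, $\X_s$-measurable by $ii)$, and at most $1/(2h)$. This proves that $\Gamma_s$ exists and has the stated bound. For general $r\leq s$, the right derivative of $\Lambda$ at $s$ is $2\E[y\Gamma_s]$. A convex function is the integral of its right derivative, and this derivative increases. These are the two remaining assertions of $iv)$.

For $v)$, Proposition \ref{convex} shows that the sum telescopes, up to an exponentially small error, to the difference of the increments $m_{j+1}-m_j$ at $j(s_2)$ and at $j(s_1)$. One step in $j$ is a step $\frac12\ep\log2$ in depth. By convexity, the increment at $j(s)$ divided by this step converges to $\Lambda'(s)=2\E[y\Gamma_s]$ wherever $\Lambda$ is differentiable.
\end{proof}

\begin{remark}
By $i)$, the variance of $M^x_s$ is the limit of the connected two-point function of $x$ at distance $e^{-s/\ep}$. So $\X_s$ is nontrivial exactly when correlations of some bounded observable survive an exponentially large separation of scales. This is the regime of weak coupling in a $\sigma$-model, and the $\X_s$ are the slices of its target space.
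\end{remark}

\section{The Ricci flow}\label{s5}
\subsection{Smooth targets}
\begin{definition}\label{target}
Let $I$ be an open interval of depths. A \emph{target} over $I$ consists of a closed connected manifold $N$, smooth families of Riemannian metrics $g_s$ and vector fields $V_s$, and $\X_s$-measurable random points $\phi_s\in N$, such that
\[
\E[f(\phi_t)|\F_s]=f_s(\phi_s)
\]
for all $s<t$ in $I$ and all $f\in C^\infty(N)$. Here $f_s=P_{s,t}f$ is the solution of
\[
(\partial_s+\Delta_{g_s}+V_s)f_s=0,\qquad f_t=f.
\]
\end{definition}

Thus the metric is read off from the logarithmic growth of fluctuations, as it is for the free field. We do not ask that $\phi_s$ generate $\X_s$, so the theories may have other order parameters and any amount of additional matter. Put
\[
\mathcal T=\Ric-\tfrac12(\partial_sg+\mathcal L_Vg),\qquad q_s(f)=|\Hess f|^2+\mathcal T(\nabla f,\nabla f).
\]
If we pull everything back by the flow of $V$, then $V$ becomes zero and $\mathcal T$ transforms as a tensor. So $\mathcal T=0$ is the Ricci flow in the time $-s$, and $\mathcal T\geq0$ is the definition of a super Ricci flow \cite{MT}.

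\begin{theorem}\label{ricci}
Every target is a super Ricci flow:
\[
\partial_sg+\mathcal L_Vg\leq2\Ric(g).
\]
Moreover, let $x$ be an observable representing $f(\phi_t)$ as in Theorem \ref{main} $ii)$. For $r<s_1<s_2<t$ in $I$ and every weight $y$ at depth $r$,
\begin{equation}\label{defect}
\lim\frac1{\ep\log2}\sum_{j(s_1)\leq j<j(s_2)}\omega(yQ_j^2)=2\int_{s_1}^{s_2}\E\big[y\,q_s(f_s)(\phi_s)\big]\,ds.
\end{equation}
\end{theorem}
\begin{proof}
For the martingale $M_s=f_s(\phi_s)$ we have $\Gamma_s=|\nabla f_s|^2(\phi_s)$. Bochner's formula reads
\begin{equation}\label{bochner}
(\partial_s+\Delta+V)|\nabla f_s|^2=2q_s(f_s).
\end{equation}
Together with Theorem \ref{main} $v)$ this gives \eqref{defect}.

The law of $\phi_r$ has a positive density, because the heat kernel is positive. So Theorem \ref{main} $iv)$ says that $|\nabla f_r|^2\leq P_{r,s}|\nabla f_s|^2$ everywhere on $N$. Differentiating at $r=s$ and using \eqref{bochner}, we get $q_s(f_s)\geq0$. Letting $s\uparrow t$ gives $q_t(f)\geq0$ for all $f$. At a given point we can prescribe the gradient of $f$ and make its Hessian vanish. Hence $\mathcal T\geq0$.
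\end{proof}

The left side of \eqref{defect}, as $r$, $y$ and $t$ vary, determines the functions $q_s(f)$. Recall that $Q_j$ is the wave operator applied to $x$, and that one step in $j$ is a step $\frac12\ep\log2$ in depth. So \eqref{defect} says that $q_s(f)(p)$ is the mean square of the smeared field $\partial_u\partial_vf(\phi)$, in units of $\ep\log2$, given that $\phi_s=p$.

The classical wave map equation for a torsion-free connection states that $\partial_u\partial_v\phi^i=0$ wherever $\phi=p$, if the $\phi^i$ are normal coordinates at $p$. Accordingly we say that a target \emph{satisfies a wave map equation} if, for every $s$ and $p$, there are coordinates $f^i$ near $p$ whose mean squares $q_s(f^i)(p)$ vanish. No relation between these coordinates and the metric is required.

\begin{corollary}\label{friedan}
A target satisfies a wave map equation if and only if it is a Ricci flow. In that case the connection is the Levi-Civita connection of $g_s$.
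\end{corollary}
\begin{proof}
By Theorem \ref{ricci} both terms of $q_s$ are nonnegative. So $q_s(f^i)(p)=0$ forces $\Hess f^i=0$ and $\mathcal T(\nabla f^i,\nabla f^i)=0$ at $p$. The gradients span the tangent space and $\mathcal T\geq0$, so $\mathcal T=0$. For the converse take Riemannian normal coordinates.
\end{proof}

\begin{remark}
The law of $\phi_s$ solves the adjoint of the equation for $f_s$. For $V=0$ this is the conjugate heat equation, which Perelman \cite{Per} couples to the Ricci flow and which describes the dilaton in physics.
\end{remark}

\begin{example}
Every flat super Ricci flow occurs. Let $g_s$, for $s_0\leq s\leq s_1$, be a smooth non-increasing family of inner products on $\R^k$. Take the $\R^k$-valued generalized free field $\varphi$ whose matrix valued mass distribution is supported in $[e^{s_0/\ep},e^{s_1/\ep}]$ and gives $[0,e^{s/\ep}]$ the mass $4\pi\ep\,g_s^{-1}$. Its Weyl operators generate a theory.

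At equal times the two-point function of mass $m$ is $K_0(m|\xi|)/2\pi$. So the covariance of $\varphi$ at distance $e^{-s/\ep}$ tends to $C_s=2\int_{s_0}^sg_r^{-1}dr$. Let $h_t$ be a smooth probability density of width $e^{-t/\ep}$, and put $W=e^{ia\cdot\varphi(h_t)}$ for $a\in\Z^k$. All moments of the $W[s]$ are Gaussian integrals. Evaluating them gives
\[
M_s^W=e^{-\frac12a\cdot(C_t-C_s)a}\,e^{ia\cdot\phi_s},
\]
where $\phi_s$ is a Gaussian process of covariance $C_{\min(s,s')}$, taken modulo $2\pi\Z^k$. Hence the torus with the metrics $g_s$ is a target. If $g_s$ is constant, then $\varphi$ is a free field of a single mass and $\mathcal T=0$. Otherwise $\mathcal T=-\frac12\partial_sg$ is the contribution of the heavier fields.
\end{example}

\subsection{Spheres and asymptotic freedom}
In the presence of enough symmetry we need not assume that the order parameter is a diffusion, or that its metric is smooth in $s$. Internal symmetries of the theories that fix the vacuum act on the order parameters, preserving $\E$ and each $\X_s$.

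\begin{theorem}\label{sphere}
Let $O(k+1)$ act on each theory by internal symmetries fixing the vacuum. Suppose that for $s\in I$ the $\sigma$-algebra $\X_s$ is generated by an equivariant random point $\phi_s$ of the unit sphere $S^k$, and that $\phi_s$ is continuous in probability. Then $\phi_s$ is Brownian motion for round metrics of radii $\varrho(s)\in(0,\infty]$, and
\[
\varrho(s')^2\leq\varrho(s)^2+2(k-1)(s'-s)\qquad\text{for }s<s'.
\]
\end{theorem}
\begin{proof}
Fix $t\in I$. By the Markov property and equivariance, $M_s=\E[\phi_t|\F_s]$ equals $a(s)\phi_s$ for a scalar $a(s)=a(s,t)$. The function $a(s,t)$ is continuous, equals $1$ on the diagonal, and satisfies $a(r,t)=a(r,s)a(s,t)$. It is therefore positive. By Theorem \ref{main}, $M$ is a continuous martingale and $a^2=\E|M|^2$ is convex.

By polarization we obtain a matrix $\Gamma_s^{ij}$, which is an equivariant function of $\phi_s$. Its radial component vanishes. Indeed,
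\[
2M_s\cdot(M_{s+h}-M_s)=a(s+h)^2-a(s)^2-|M_{s+h}-M_s|^2
\]
is $O(h)$ in $L^2$, by Proposition \ref{fourth}. Hence
\[
\Gamma_s^{ij}=\theta'(s)\,a(s)^2\,(\delta^{ij}-\phi_s^i\phi_s^j),\qquad\theta=k^{-1}\log a,
\]
where the coefficient is found by taking the trace and $\theta'$ is the right derivative. By It\^o's formula, $\phi=M/a$ is the diffusion with generator $\theta'(s)\Delta_{S^k}$. Thus $\varrho^2=1/\theta'$, and this does not depend on $t$.

Let $r<s$ and $\delta=\theta(s)-\theta(r)$. Given $\phi^1_r=0$, the expectation of $(\phi_s^1)^2$ is $(1-e^{-2(k+1)\delta})/(k+1)$. Both sides of the inequality $\Gamma_r^{11}\leq\E[\Gamma_s^{11}|\F_r]$ are continuous functions of $\phi_r$, whose law is uniform. Evaluating them at $\phi_r^1=0$ gives
\[
\theta'(r)\leq\theta'(s)\,e^{2k\delta}\Big(1-\frac{1-e^{-2(k+1)\delta}}{k+1}\Big)=\theta'(s)\,e^{2(k-1)\delta+O(\delta^2)}.
\]
Subdividing the interval, we conclude that $G=\theta'w$ is non-decreasing, where $w=e^{2(k-1)\theta}$. Now $w'=2(k-1)G$ and $\varrho^2=w/G$. If $G(s)=0$ there is nothing to prove. Otherwise
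\[
\varrho(s')^2=\frac{w(s)+2(k-1)\int_s^{s'}G}{G(s')}\leq\varrho(s)^2+2(k-1)(s'-s).\qedhere
\]
\end{proof}

\begin{remark}
For the action $\frac1{2T}\int|\partial\phi|^2$ of the $O(N)$-model, fluctuations grow at the rate $T/2\pi$ per unit of $\log(1/L)$. Our normalization therefore corresponds to $1/T=\varrho^2/4\pi\ep$, with $N=k+1$. The theorem becomes
\[
\frac{d(1/T)}{d\log(1/L)}\leq\frac{N-2}{2\pi}.
\]
The right side is the one-loop value of \cite{Pol}. No choice of additional fields makes the sphere shrink faster towards long distances. Strict inequality is expected for the Wess--Zumino--Witten model on $S^3$, whose radius is constant and whose equation of motion has a torsion term.
\end{remark}

\subsection{Landau poles}
Taking the trace in Theorem \ref{ricci} and integrating over $N$ gives
\[
\frac d{ds}\operatorname{Vol}(N,g_s)\leq\int_N\operatorname{Scal}(g_s)\,d\mathrm{vol}.
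\]
For a surface the right side is $4\pi\chi(N)$. So if $\chi(N)<0$, a target of area $A$ at depth $s$ cannot be continued beyond the depth $s+A/(4\pi|\chi(N)|)$. In any dimension there is the following obstruction.

\begin{corollary}\label{amenable}
If $N$ is a target over an interval $(s_0,\infty)$, then $\pi_1(N)$ is amenable.
\end{corollary}
\begin{proof}
Lift $g_s$ and $V_s$ to the universal cover $\tilde N$, where the inequality $\mathcal T\geq0$ still holds. Let $f\in C_c^\infty(\tilde N)$ and $f_s=P_{s,t}f$. By \eqref{bochner},
\[
(\partial_s+\Delta+V)\big(2(t-s)|\nabla f_s|^2+f_s^2\big)=4(t-s)\,q_s(f_s)\geq0.
\]
The geometry is bounded on compact intervals of depth, so the maximum principle applies. It gives $2(t-s)|\nabla f_s|^2\leq\|f\|_\infty^2$.

Fix $s$ and $p\in\tilde N$. For $\gamma\in\pi_1(N)$, the heat kernels issuing from $p$ and from $\gamma p$ therefore differ in total variation by at most $d_{g_s}(p,\gamma p)/\sqrt{2(t-s)}$. Integrate the first kernel over the translates of a fundamental domain. This defines probability measures $\mu_t$ on $\pi_1(N)$ with $\|\gamma\mu_t-\mu_t\|_1\to0$ as $t\to\infty$, for every $\gamma$. That is Reiter's condition for amenability.
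\end{proof}

In particular, no choice of additional fields allows a closed hyperbolic manifold to remain a target at all depths.

\end{document}
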